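\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[neveradjust]{paralist}
\usepackage{hyperref}

\parskip\medskipamount

\theoremstyle{plain}
\newtheorem{thm1}{Theorem}
\newtheorem{cor1}[thm1]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\NN{\mathbb{N}}
\def\FF{\mathbb{F}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\CAT{\mathrm{CAT}(0)}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator\rk{\mathsf{rk}}
\DeclareMathOperator\conv{\mathsf{conv}}
\DeclareMathOperator\proj{\mathsf{proj}}
\DeclareMathOperator\Cone{\mathsf{Cone}}

\title{Flat closing in buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

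\begin{document}

\begin{abstract}
The flat closing problem asks whether a group acting geometrically on a $\CAT$ space with an $n$-dimensional flat must contain~$\ZZ^n$. We show that the answer is yes for groups of automorphisms of buildings of any type of finite rank, and more generally of their convex subcomplexes. We prove the same for Kac--Moody groups over finite fields, whose natural actions are not cocompact. The proofs study the chambers that an automorphism displaces by a straight element of the Weyl group.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(\Delta,\delta)$ be a building of type $(W,S)$, with $S$ finite. This paper is about the \textit{$n$-flats}, that is, the isometrically embedded copies of $\RR^n$, in the $\CAT$ realisation $|\Delta|$. If a group $G$ acts properly and cocompactly on a proper $\CAT$ space, then every subgroup $\ZZ^n$ of $G$ preserves an $n$-flat. This flat is \textit{periodic}, meaning that its stabiliser acts cocompactly on it. Gromov's \textit{flat closing problem} \cite[\S6.B]{Gro} asks for the converse: if there is an $n$-flat, must $G$ contain~$\ZZ^n$?

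Our main result solves this problem for buildings and their convex subcomplexes. A set $Y$ of chambers is \textit{convex} if it contains every minimal gallery between two of its members. An \textit{automorphism} of $Y$ is a permutation preserving $\delta$. We say that a group of automorphisms acts \textit{geometrically} on $Y$ if $Y$ is locally finite, the chamber stabilisers are finite, and there are finitely many orbits. The action need not be faithful or extend to $\Delta$, and $\Delta$ need not be thick or locally finite.

\begin{thm1}\label{thm:main}
Let $Y$ be a convex set of chambers in a building of finite rank, and let $G$ act geometrically on~$Y$. If $|Y|$ contains an $n$-flat then $G$ has a subgroup isomorphic to $\ZZ^n$, and $|Y|$ contains a periodic $n$-flat.
\end{thm1}

Automorphisms that permute the types are also covered, by passing to a subgroup of finite index.

When $Y=\Delta$ the best value of $n$ can be read from the diagram. Give an irreducible subset $K\subseteq S$ the value $0$ if it is spherical, $|K|-1$ if it is affine, and $1$ otherwise. Let $\rk(W)$ be the maximum, over $J\subseteq S$, of the sum of the values of the irreducible components of~$J$. By work of Krammer \cite{Kra}, this is the largest rank of a free abelian subgroup of~$W$.

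\begin{cor1}\label{cor:hyp}
Let $G$ and $Y$ be as in Theorem~\ref{thm:main}.
\begin{compactenum}[$(1)$]
\item The group $G$ is word hyperbolic if and only if it does not contain~$\ZZ^2$.
\item If $Y=\Delta$ then the largest rank of a free abelian subgroup of $G$ is $\rk(W)$.
\end{compactenum}
\end{cor1}

In the case $Y=\Delta$ we can also say where the periodic flats lie. Call a flat \textit{rational} if it lies in an apartment and is periodic for the action of $W$ on that apartment.

\begin{thm1}\label{thm:density}
Let $G$ act geometrically on a building $\Delta$ of finite rank. Every periodic flat is rational, and every bounded subset of a rational $n$-flat is contained in a periodic $n$-flat.
\end{thm1}

The method reaches some actions that are not cocompact. A split minimal Kac--Moody group over $\FF_q$ acts properly on the product $\Delta_+\times\Delta_-$ of its two buildings. If its Weyl group is infinite and $q$ is large then it is a non-uniform lattice, and in irreducible non-affine types these lattices provide finitely generated simple groups \cite{CR}. The largest flats of $|\Delta_+|\times|\Delta_-|$ have dimension $2\rk(W)$, whereas the Weyl group only supplies abelian subgroups of half this rank.

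\begin{thm1}\label{thm:KM}
Let $G$ be a split minimal Kac--Moody group over a finite field, with Weyl group~$W$. The largest rank of a free abelian subgroup of $G$ is $2\rk(W)$. In particular $G$ contains $\ZZ^2$ whenever $W$ is infinite.
\end{thm1}

We now describe earlier work. Flat closing holds for lattices in semisimple Lie groups \cite{PR} and for closed real analytic manifolds \cite{BS}. A counterexample for general $\CAT$ spaces has been announced by Martelli \cite{Mart}, so some hypothesis on the space is needed. For Euclidean buildings, existence and density of periodic apartments are due to Ballmann and Brin \cite{BB}; see also \cite{CC}, and \cite{Wise} for products of trees. Caprace and Zadnik \cite{CZ} found $\ZZ^d$ in every group acting geometrically on a geodesically complete product of $d$ factors. The closest result to Theorem~\ref{thm:main} is that of Caprace and Haglund \cite{CH}, who proved it when $\Delta$ is thin, so that $G$ acts through a subgroup of~$W$. They also showed that every flat of a building lies in an apartment, and we use this. We know of no earlier proof of Theorem~\ref{thm:main} for buildings of general type, even when $Y=\Delta$. For Kac--Moody groups with affine Cartan matrix, Theorem~\ref{thm:KM} belongs to the classical theory of tori in $S$-arithmetic groups; otherwise it appears to be new.

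Our language of displacements is taken from the paper of Neyt, Parkinson and Van Maldeghem \cite{NPV} on spherical buildings. They analyse an automorphism $\theta$ through the sets
$$
\Delta_w(\theta)=\{C\in\Delta\mid \delta(C,\theta C)=w\},
$$
and call $\theta$ \textit{uniclass} if the elements $w$ that occur lie in one (twisted) conjugacy class. Two of their results have analogues here. First, the class of the displacement does not change as long as the chambers and their images stay in a thin convex hull \cite[Lemma~2.13]{NPV}. Second, when $w$ is shortest in the class, $\Delta_w(\theta)$ carries a geometry whose type is determined inside $W$ \cite[Theorem~5.1]{NPV}. We work with \textit{straight} elements $w$, those with $\ell(w^k)=k\ell(w)$ for all $k\geq 0$. A single chamber with straight displacement forces $\theta$ to be uniclass on a whole thin convex set. As a result, certain abelian subgroups of $W$ act on $\Delta_w(\theta)$, and a finiteness argument transfers them to~$G$. We do not use the classification theorem of~\cite{NPV}.

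If $Y=\Delta$ then $w$ can be chosen in advance, up to a power, and the argument is short. For a general convex set the given flat need not be rational, and $w$ has to be extracted from it. For Kac--Moody groups the difficulty is to keep the flat in a bounded part of the quotient.

Section~\ref{sec:1} collects background. Section~\ref{sec:2} studies straight displacements and proves a closing criterion (Theorem~\ref{thm:closing}). Section~\ref{sec:3} produces suitable straight elements from an arbitrary flat (Theorem~\ref{thm:extract}). In Section~\ref{sec:4} we prove Theorem~\ref{thm:main}, Corollary~\ref{cor:hyp} and Theorem~\ref{thm:density}. Section~\ref{sec:5} treats twin buildings and proves Theorem~\ref{thm:KM}.

\section{Background and preliminary results}\label{sec:1}

This section fixes notation and states the known results that we use. Unless another source is given, they can be found in \cite{AB,Dav}.

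\subsection{Coxeter groups}

Let $V$ be the geometric representation of $W$, with basis $\{\alpha_s\mid s\in S\}$, invariant form $B$ normalised by $B(\alpha_s,\alpha_s)=1$, and root system~$\Phi$. Write $r_\alpha$ for the reflection in~$\alpha$. The group $W$ is discrete in $\mathsf{GL}(V)$, and so a bounded subset of $V$ contains only finitely many roots. For $J\subseteq S$ let $V_J$ be the span of $\{\alpha_s\mid s\in J\}$. The root system of $W_J$ is $\Phi_J=\Phi\cap V_J$. If $K$ is an irreducible component of $J$ and $x\in W_J$, then $x_K$ denotes the component of $x$ in~$W_K$.

The \textit{inversion set} $N(x)$ consists of the positive roots whose walls separate $1$ from~$x$. If $x=s_1\cdots s_l$ is reduced then
\begin{equation}\label{eq:inv}
N(x)=\{s_1\cdots s_{i-1}\alpha_{s_i}\mid 1\leq i\leq l\}.
\end{equation}
These roots have the same span as $\alpha_{s_1},\ldots,\alpha_{s_l}$, and their reflections generate $\<s_1,\ldots,s_l\>$. The set $\conv\{x,y\}$ of elements on minimal galleries from $x$ to $y$ is convex. It consists of the elements that no wall separates from both $x$ and~$y$.

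We need three further facts.
\begin{compactenum}[(C1)]
\item By Selberg's lemma, $W$ has a torsion free normal subgroup $W^\circ$ of finite index. If two distinct reflections are congruent modulo $W^\circ$ then their product has infinite order.
\item If $K$ is irreducible, and some nonzero vector of $V_K$ with nonnegative coordinates is orthogonal to $V_K$, then $K$ is affine. (By the Perron--Frobenius theorem, $B$ is then positive semidefinite and degenerate on~$V_K$.) The infinite dihedral type counts as affine.
\item There are only finitely many \textit{cone types}
$$\Cone(x)=\{y\in W\mid \ell(xy)=\ell(x)+\ell(y)\}.$$
This is a theorem of Brink and Howlett \cite{BrH}.
\end{compactenum}

The following is the usual pumping argument.

\begin{lemma}\label{lem:pump}
If $u\in\Cone(x)$ and $\Cone(xu)=\Cone(x)$ then $u$ is straight.
\end{lemma}

\begin{proof}
If $u^k\in\Cone(x)=\Cone(xu)$ then $\ell(xu^{k+1})=\ell(x)+\ell(u)+\ell(u^k)$. This forces $\ell(u^{k+1})=\ell(u)+\ell(u^k)$ and $u^{k+1}\in\Cone(x)$. Now use induction.
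\end{proof}

\subsection{Buildings}

We identify a building with its set of chambers, and regard $W$ as a thin building with $\delta(x,y)=x^{-1}y$. An \textit{isometry} is a map preserving~$\delta$.
\begin{compactenum}[(B1)]
\item Suppose that $\ell(xy)=\ell(x)+\ell(y)$. If $\delta(C,D)=x$ and $\delta(D,E)=y$ then $\delta(C,E)=xy$, and $D$ is the only chamber at these distances from $C$ and~$E$. In particular an isometry $\conv\{x',y'\}\to\Delta$ is determined by its values at $x'$ and $y'$, and its image lies in every convex set containing these two values.
\item Every isometry from a subset of $W$ to $\Delta$ extends to~$W$. The images of the isometries $W\to\Delta$ are the \textit{apartments}.
\item For a residue $R$ and a chamber $C$, the chamber $\proj_RC$ of $R$ lies on a minimal gallery from $C$ to any given chamber of~$R$. Hence it lies in every convex set that contains $C$ and meets~$R$.
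\end{compactenum}

\subsection{The Davis realisation}

The Davis realisation $|\Delta|$ is a complete $\CAT$ space, and is a union of isometric compact chambers. For $Y\subseteq\Delta$ let $|Y|$ be the union of the chambers in~$Y$. If $Y$ is convex then $|Y|$ is closed and convex. A geometric action on $Y$ induces a proper cocompact isometric action on the proper $\CAT$ space~$|Y|$.

Write $\Sigma=|W|$. An isometry $\psi:W\to\Delta$ induces an isometric embedding $\Sigma\to|\Delta|$, which we also call~$\psi$. The \textit{wall} $M_\alpha\subseteq\Sigma$ is the fixed point set of~$r_\alpha$. Walls are convex, form a locally finite family, and each has two sides.
\begin{compactenum}[(D1)]
\item The chambers containing a point of $|\Delta|$ form a spherical residue. For $p\in\Sigma$ this residue is a coset $yW_I$, the stabiliser of $p$ is $yW_Iy^{-1}$, and $p\in M_\alpha$ if and only if $\alpha\in yV_I$. In particular, if $M_\alpha$ meets $M_\beta$ then $r_\alpha r_\beta$ has finite order and $|B(\alpha,\beta)|\leq 1$.
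\item A geodesic line of $\Sigma$ that meets a wall $M$ either lies in $M$, or meets it in exactly one point and changes sides there. (The Coxeter cells are prisms near $M$, so $M$ has a neighbourhood of the form $M\times(-\epsilon,\epsilon)$.)
\item If $\psi:W\to\Delta$ is an isometry and $\cA$ is an apartment, then there is an isometry $\psi':W\to\cA$ with $\psi'(p)=\psi(p)$ for all $p\in\Sigma$ such that $\psi(p)\in|\cA|$.
\item Every flat of $|\Delta|$ lies in the realisation of an apartment \cite[Theorem~E]{CH}.
\end{compactenum}

Finally we recall two general theorems. By the \textit{flat torus theorem} \cite[II.7.1]{BH}, a group $\ZZ^n$ acting properly by semisimple isometries on a complete $\CAT$ space acts cocompactly on some $n$-flat. Semisimplicity is automatic for elements of a group acting properly and cocompactly, and for automorphisms of $|\Delta|$ \cite{Bri}. By the \textit{flat plane theorem} \cite[III.H.1.5]{BH}, a proper cocompact $\CAT$ space with no $2$-flat is hyperbolic.

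\section{Straight displacements}\label{sec:2}

Throughout this section $Y$ is a convex set of chambers of~$\Delta$. For an automorphism $\theta$ of $Y$ we write $Y_w(\theta)=\{C\in Y\mid\delta(C,\theta C)=w\}$. For the general theory of straight elements see \cite{Kra,Mar1}.

\subsection{The hull of a straight element}

Let $w\in W$ be straight. Then $w^j\in\conv\{w^i,w^k\}$ whenever $i\leq j\leq k$. Hence the increasing union
$$
\Omega_w=\bigcup_{k\geq 0}\conv\{w^{-k},w^k\}
$$
is the smallest convex set containing $\<w\>$. We have $w\Omega_w=\Omega_w$, and $\Omega_{w^m}=\Omega_w$ for all $m\geq 1$.

\begin{lemma}\label{lem:hull}
An element $x$ lies in $\Omega_w$ if and only if every wall separating $1$ from $x$ separates two powers of~$w$.
\end{lemma}

\begin{proof}
If all powers of $w$ lie on one side of a wall then so does~$\Omega_w$. This proves one direction. Conversely, a wall separating two powers of $w$ separates $w^{-k}$ from $w^k$ for all large~$k$. Choose $k$ so that this holds for the finitely many walls separating $1$ from~$x$. A wall separating $x$ from both $w^{-k}$ and $w^k$ would separate $x$ from $1$, contrary to the choice of~$k$. Thus $x\in\conv\{w^{-k},w^k\}$.
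\end{proof}

The next proposition says that one straight displacement makes an automorphism uniclass on a copy of~$\Omega_w$.

\begin{prop}\label{prop:chart}
Let $w$ be straight, let $\theta$ be an automorphism of $Y$, and let $C\in Y_w(\theta)$. There is a unique isometry $\phi_C:\Omega_w\to Y$ with $\phi_C(w^k)=\theta^kC$ for all $k\in\ZZ$. For $x\in\Omega_w$ we have
$$
\theta\phi_C(x)=\phi_C(wx)\quad\text{and}\quad \delta(\phi_C(x),\theta\phi_C(x))=x^{-1}wx.
$$
\end{prop}

\begin{proof}
By straightness and (B1) we have $\delta(\theta^iC,\theta^kC)=w^{k-i}$. So $w^k\mapsto\theta^kC$ is an isometry, and by (B2) it extends to~$\Omega_w$. By (B1) the extension is unique and takes values in~$Y$. The isometries $x\mapsto\theta\phi_C(x)$ and $x\mapsto\phi_C(wx)$ agree on $\<w\>$, and so they are equal. The last formula follows.
\end{proof}

\subsection{Adapted subgroups}

\begin{defn}
A subgroup $A\leq W$ is \textit{adapted} to the straight element $w$ if it is free abelian of finite rank, contains $w$, and satisfies $A\Omega_w=\Omega_w$.
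\end{defn}

An adapted subgroup is contained in $\Omega_w$, and is also adapted to the positive powers of~$w$. If $K$ is affine, we let $W_K$ act on its Euclidean space $E_K$ of dimension $|K|-1$. A translation is \textit{parallel} to a wall of $E_K$ if it preserves that wall.

\begin{lemma}\label{lem:adapted}
Let $w\in W_J$ be straight, and suppose that $w_K$ is a translation for each affine component $K$ of~$J$. For affine $K$, let $A_K$ be the group of translations in $W_K$ that are parallel to every wall of $E_K$ to which $w_K$ is parallel. For the other components let $A_K=\<w_K\>$. Then $\prod_KA_K$ is adapted to~$w$.
\end{lemma}

\begin{proof}
Length is additive over the components. So each $w_K$ is straight, and in particular is trivial or of infinite order, and $\Omega_w=\prod_K\Omega_{w_K}$. It remains to check that $A_K$ preserves $\Omega_{w_K}$ when $K$ is affine. A wall of $E_K$ separates two powers of $w_K$ if and only if it is not parallel to~$w_K$. By Lemma~\ref{lem:hull}, $\Omega_{w_K}$ is therefore an intersection of half-spaces bounded by walls parallel to~$w_K$. The group $A_K$ preserves each of these half-spaces.
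\end{proof}

\subsection{A closing criterion}

We now transfer adapted subgroups from $W$ to a group acting on~$Y$. The finiteness step in the proof is the classical reason why centralisers in cocompact groups act cocompactly on sets of minimal displacement; compare \cite{Rua,CZ}.

\begin{thm}\label{thm:closing}
Suppose that $Y$ is locally finite and that $G$ acts on $Y$ by automorphisms with finite stabilisers. Let $A$ be adapted to the straight element $w$, let $\theta\in G$, and let $C\in Y_w(\theta)$. If $\phi_C(A)$ meets only finitely many $G$-orbits, then there are a subgroup $A'$ of finite index in $A$ and an injective homomorphism $\pi:A'\to G$ such that
$$
\pi(a)\phi_C(x)=\phi_C(ax)\quad\text{for all $a\in A'$ and $x\in\Omega_w$}.
$$
\end{thm}

\begin{proof}
For $D\in Y_w(\theta)$ and $a\in A$ put $D\cdot a=\phi_D(a)$. Since $a$ commutes with $w$, Proposition~\ref{prop:chart} shows that $D\cdot a\in Y_w(\theta)$. The isometry $x\mapsto\phi_D(ax)$ is defined on $\Omega_w$ and sends $w^k$ to $\theta^k(D\cdot a)$. By uniqueness,
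\begin{equation}\label{eq:action}
\phi_{D\cdot a}(x)=\phi_D(ax).
\end{equation}
Thus $A$ acts on $Y_w(\theta)$. Let $Z$ be the centraliser of $\theta$ in~$G$. It also acts on $Y_w(\theta)$, and uniqueness gives $\phi_{zD}=z\phi_D$ for $z\in Z$. So the two actions commute.

Each orbit $GD$ meets $Y_w(\theta)$ in finitely many $Z$-orbits. Indeed, if $gD\in Y_w(\theta)$ then $g^{-1}\theta g$ lies in the finite set $\{h\in G\mid\delta(D,hD)=w\}$, and $g^{-1}\theta g$ determines the coset~$Zg$. By hypothesis, the $A$-orbit of the point $ZC$ of $Z\backslash Y_w(\theta)$ is therefore finite.

Consider the group $H=\{(z,a)\in Z\times A\mid zC=C\cdot a\}$. We have just shown that its image in $A$ has finite index, and the kernel of $H\to A$ is finite. So $H$ is finitely generated with finite commutator subgroup. Its centre then has finite index, and hence $H$ has a free abelian subgroup $H'$ of finite index. This subgroup maps isomorphically onto a subgroup $A'$ of finite index in $A$, and so it is the graph of a homomorphism $\pi:A'\to Z$. By \eqref{eq:action},
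$$\pi(a)\phi_C(x)=\phi_{\pi(a)C}(x)=\phi_{C\cdot a}(x)=\phi_C(ax).$$
Since $\phi_C$ is injective, so is~$\pi$.
\end{proof}

\section{Flats in Coxeter complexes}\label{sec:3}

In this section $F$ is an $n$-flat of $\Sigma$, with $n\geq 1$. We look for straight elements along $F$ that have large adapted subgroups. Studying a flat through the walls that cut it is the method of Caprace and Haglund~\cite{CH}, and Proposition~\ref{prop:affine} is a version of their structure theory. We only need it far out along a ray, where there is a short direct proof.

\subsection{Transversal walls}

A wall is \textit{transversal} if it meets $F$ but does not contain~$F$.

\begin{lemma}\label{lem:transversal}
A transversal wall meets $F$ in an affine hyperplane, whose two sides lie on the two sides of the wall. These hyperplanes fall into finitely many parallel classes.
\end{lemma}

\begin{proof}
Let $M$ be transversal. By (D2) the set $M\cap F$ is a proper affine subspace of $F$, and $F$ has points on both sides of~$M$. So $F\setminus M$ is disconnected, and the first statement follows. Walls with non-parallel hyperplanes meet. By (D1) and (C1) their reflections are not congruent modulo $W^\circ$, so there are at most $[W:W^\circ]$ classes.
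\end{proof}

We number the classes $1,\ldots,d$, and speak of the \textit{class} of a transversal wall, or of its roots. A point of $F$ is \textit{generic} if it lies on no transversal wall. The walls through a generic point are those containing $F$, and so its stabiliser fixes $F$ pointwise.

Fix a generic point $p_0$ and a chamber $x_0$ containing it. For generic $p$, let $x(p)$ be the projection of $x_0$ onto the residue of chambers containing~$p$. This is the unique chamber containing $p$ that no wall containing $F$ separates from~$x_0$. Hence, for generic $p$ and~$p'$,
\begin{equation}\label{eq:sep}
\begin{gathered}
\text{a wall separates $x(p)$ from $x(p')$ if and only if}\\
\text{it is transversal and separates $p$ from $p'$.}
\end{gathered}
\end{equation}
Replacing the pair $(p_0,x_0)$ by any $(p,x(p))$ does not change the function $x(\cdot)$.

\subsection{The walls along a ray}\label{sec:ray}

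Choose a direction $v$ in $F$ that is parallel to none of the transversal hyperplanes. For each class $j$, consider the span of the roots of class $j$ whose walls meet the ray $p_0+[t,\infty)v$. This subspace of $V$ decreases with $t$, so it is eventually constant. We move $p_0$ along the ray so that all $d$ subspaces are constant for $t\geq 0$, and then translate $F$ by an element of $W$ so that $x_0=1$.

Let $\Psi$ be the set of positive roots whose walls are transversal and meet $p_0+[0,\infty)v$, and let $\Psi^j$ be the part of class~$j$. By the choice of~$p_0$,
\begin{equation}\label{eq:stable}
\text{deleting finitely many roots from $\Psi^j$ does not change its span.}
\end{equation}

Choose generic points $p_k=p_0+t_kv$ with $0=t_0<t_1<\cdots$ and $t_k\to\infty$, and put $x_k=x(p_k)$. By \eqref{eq:sep} the sets $N(x_k)$ increase, and their union is~$\Psi$. In particular $x_i^{-1}x_k\in\Cone(x_i)$ for $i\leq k$.

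Let $J$ be the set of generators occurring in reduced words for the~$x_k$. Then $\Psi$ is the disjoint union of the sets $\Psi_K=\Psi\cap\Phi_K$, where $K$ runs over the irreducible components of~$J$. By \eqref{eq:inv} the set $\Psi_K$ spans $V_K$, its reflections generate $W_K$, and $W_K\Psi_K=\Phi_K$.

\begin{prop}\label{prop:affine}
If $\Psi_K$ contains roots of two different classes then $K$ is affine.
\end{prop}

\begin{proof}
We first show that $\Psi_K$ is not the union of two nonempty mutually orthogonal sets. Otherwise their spans are orthogonal and $W_K$-invariant, and every root of $\Phi_K$ lies in one of them. As $K$ is irreducible, all its simple roots lie in the same span. The roots in the other span are then orthogonal to themselves, which is absurd.

So there are $\alpha\in\Psi_K$ and a class $j$, different from the class of $\alpha$, such that $\alpha$ is not orthogonal to~$\Psi^j$. By \eqref{eq:stable} there are infinitely many distinct roots $\beta_1,\beta_2,\ldots\in\Psi^j$ with $B(\alpha,\beta_k)\neq 0$. They all lie in~$\Phi_K$. We claim that
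\begin{equation}\label{eq:bounded}
|B(\beta_k,\beta)|\leq 3\quad\text{for all $k$ and all $\beta\in\Psi$}.
\end{equation}

If $\beta$ is not of class $j$ then $M_\beta$ meets $M_{\beta_k}$, and (D1) applies. Suppose that $\beta$ is of class $j$, and put
$$\gamma_k=r_\alpha\beta_k=\beta_k-2B(\alpha,\beta_k)\alpha.$$
The wall $M_{\gamma_k}$ contains the nonempty set $M_\alpha\cap M_{\beta_k}\cap F$. If it were transversal of class $j$, it would therefore contain the hyperplane $M_{\beta_k}\cap F$. Since $\alpha$ is a linear combination of $\beta_k$ and $\gamma_k$, (D1) would then show that $M_\alpha$ contains this hyperplane too. This is impossible, as $\alpha$ is not of class~$j$.

Thus $M_{\gamma_k}$ either contains $F$ or is transversal of a class other than~$j$. In both cases it meets~$M_\beta$. The wall $M_\alpha$ meets both $M_\beta$ and $M_{\beta_k}$, and so (D1) gives
$$
|B(\beta_k,\beta)|\leq|B(\gamma_k,\beta)|+2|B(\alpha,\beta_k)|\,|B(\alpha,\beta)|\leq 3.
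$$
This proves the claim.

Fix a norm on~$V$. The $\beta_k$ are distinct, so $\|\beta_k\|\to\infty$. Let $\eta$ be a limit point of the vectors $\beta_k/\|\beta_k\|$. It is a nonzero vector of $V_K$ with nonnegative coordinates. By \eqref{eq:bounded} it is orthogonal to $\Psi_K$, and hence to~$V_K$. Now apply (C2).
\end{proof}

We attach an integer $m_K$ to each component $K$ of~$J$. If $K$ is not affine, let $m_K=1$ if $\Psi_K$ is infinite, and $m_K=0$ otherwise. If $K$ is affine, the walls of $E_K$ fall into finitely many families of parallel hyperplanes. Call a family \textit{active} if it contains the walls of infinitely many roots of~$\Psi_K$. Let $Z_K$ be the space of vectors parallel to all the inactive families, and let $m_K=\dim Z_K$.

\begin{lemma}\label{lem:growth}
We have $n\leq\sum_Km_K\leq\rk(W)$.
\end{lemma}

\begin{proof}
The second inequality is clear. For each class $j$, let $f_j$ be an affine function on $F$ that is constant on the hyperplanes of class $j$, vanishes at $p_0$, and increases in the direction~$v$. Let $Q$ be the nonempty open cone on which all $f_j$ are positive. A hyperplane of class $j$ separating $p_0$ from a point of $Q$ is a positive level set of $f_j$, and so meets the ray. Hence, for generic $p\in Q$, we have $N(x(p))\subseteq\Psi$, and in particular $x(p)\in W_J$.

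We count the chambers $x(p)$ with $p\in Q$ generic and within distance $\rho$ of $p_0$, as $\rho\to\infty$. Chambers have bounded diameter, so there are at least $\epsilon\rho^n$ of them for some $\epsilon>0$. Each has length $O(\rho)$, because $W$ acts properly and cocompactly on~$\Sigma$. It now suffices to show that $x(p)_K$ takes $O(\rho^{m_K})$ values.

Suppose that $K$ is not affine. By Proposition~\ref{prop:affine} all roots of $\Psi_K$ have the same class, and so the sets $N(x(p)_K)\subseteq\Psi_K$ are totally ordered by inclusion. Thus $x(p)_K$ is determined by its length. This gives $O(\rho)$ values, and boundedly many if $\Psi_K$ is finite.

Suppose that $K$ is affine. The alcove $x(p)_K$ is separated from the fundamental alcove by boundedly many walls of each inactive family. It therefore lies within bounded distance of a fixed affine subspace of $E_K$ with direction~$Z_K$. There are $O(\rho^{m_K})$ such alcoves of length $O(\rho)$.
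\end{proof}

\begin{thm}\label{thm:extract}
For each $i\geq 0$ there is $k_0>i$ with the following property. If $k\geq k_0$ and $u=x_i^{-1}x_k$ is straight, then some positive power of $u$ has an adapted subgroup of rank at least~$n$.
\end{thm}

\begin{proof}
Choose $k_0$ so that the walls separating $x_i$ from $x_{k_0}$ include one from each infinite set $\Psi_K$ and one from each active family. The same is then true for all $k\geq k_0$. Let $w$ be a positive power of $u$ whose affine components are translations, and let $\prod A_K$ be the adapted subgroup of Lemma~\ref{lem:adapted}. By Lemma~\ref{lem:growth} it is enough to show that $A_K$ has rank at least~$m_K$. Note that $N(u)\subseteq N(w)$, as $u$ is straight.

If $K$ is not affine and $m_K=1$, then $N(w)$ meets~$\Phi_K$. So $w_K\neq 1$, and $A_K$ has rank~$1$.

Let $K$ be affine, and put $y=(x_i)_K$. For each active family $\cF$, some wall of $y^{-1}\cF$ separates $1$ from $w_K$, and so $w_K$ is not parallel to $y^{-1}\cF$. Hence $A_K$ contains every translation of $W_K$ whose vector lies in $y^{-1}Z_K$. This subspace is an intersection of root hyperplanes, so it is rational with respect to the translation lattice of~$W_K$. Thus $A_K$ has rank at least $\dim Z_K=m_K$.
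\end{proof}

\subsection{Rational flats}

For a rational flat there is a more precise statement, which does not depend on Section~\ref{sec:ray}.

\begin{prop}\label{prop:rational}
Suppose that the stabiliser of $F$ in $W$ acts cocompactly on $F$, and that $x_0=1$. Then there are a straight element $w$ with $F\subseteq|\Omega_w|$ and a subgroup adapted to $w$ that preserves $F$ and acts cocompactly on it.
\end{prop}

\begin{proof}
The stabiliser of $F$ in $W^\circ$ acts freely, properly and cocompactly on~$F$. By Bieberbach's theorem it contains a group $A\cong\ZZ^n$ acting as a lattice of translations. Only finitely many walls contain $F$, so after passing to finite index we may assume that $A$ preserves both sides of each of them. Then $x(ap_0)=a$ for all $a\in A$.

Choose $w\in A$ whose translation vector is parallel to no transversal hyperplane. The points $w^kp_0$ lie in order on a line that crosses every transversal wall exactly once. By \eqref{eq:sep}, $w$ is straight, and the walls separating two powers of $w$ are exactly the transversal ones. So by Lemma~\ref{lem:hull}, $\Omega_w$ is the set of chambers separated from $1$ by transversal walls only.

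This set contains every $x(p)$. Since the generic points are dense in $F$, we get $F\subseteq|\Omega_w|$. Finally, each $a\in A$ lies in $\Omega_w$ and permutes the transversal walls, and so $a\Omega_w=\Omega_w$.
\end{proof}

\section{Cocompact actions}\label{sec:4}

We now combine the results of the previous two sections.

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:hyp}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n\geq 1$. By (D4) the given flat is $\psi(F)$, for an isometry $\psi:W\to\Delta$ and an $n$-flat $F\subseteq\Sigma$. We use the notation of Section~\ref{sec:ray}, precomposing $\psi$ with an element of $W$ to achieve $x_0=1$.

The chambers $\psi(x_k)$ need not lie in $Y$, so we first replace them. Let $R_k$ be the residue of chambers of $\Delta$ containing $\psi(p_k)$. It meets $Y$, because $\psi(p_k)\in|Y|$. Choose $C_0\in Y\cap R_0$ and put $C_k=\proj_{R_k}C_0$. By (B3) we have $C_k\in Y$. We claim that
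\begin{equation}\label{eq:lift}
\delta(C_i,C_k)=x_i^{-1}x_k\quad\text{for all $i\leq k$}.
\end{equation}

Let $\cA$ be an apartment containing $C_0$ and~$C_k$. The convex set $|\cA|$ contains $\psi(p_i)$ for all $i\leq k$. By (D3) there is an isometry $\psi':W\to\cA$ agreeing with $\psi$ at $p_0,\ldots,p_k$. The stabiliser of $p_0$ fixes $F$ pointwise and is transitive on the chambers containing $p_0$, so we may assume that $\psi'(1)=C_0$. Now $x_i$ is the projection of $1$ onto the residue of $p_i$, and by (B3) the projection of $C_0$ onto $R_i$ can be computed in~$\cA$. Hence $\psi'(x_i)=C_i$ for all $i\leq k$, and \eqref{eq:lift} follows.

There are finitely many $G$-orbits on $Y$, and finitely many cone types by (C3). So there is an infinite set of indices $k$ on which both $GC_k$ and $\Cone(x_k)$ are constant. Take $i$ in this set, and then take $k\geq k_0$ in this set, with $k_0$ as in Theorem~\ref{thm:extract}. By Lemma~\ref{lem:pump} the element $u=x_i^{-1}x_k$ is straight. Hence some power $w=u^m$, with $m\geq 1$, has an adapted subgroup $A$ of rank at least~$n$.

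Choose $g\in G$ with $gC_i=C_k$, and let $\theta=g^m$. By \eqref{eq:lift} and straightness, $C_i\in Y_w(\theta)$. Theorem~\ref{thm:closing} now embeds a subgroup of finite index of $A$ in~$G$. So $G$ contains $\ZZ^n$, and the flat torus theorem gives a periodic $n$-flat in~$|Y|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
(1) A hyperbolic group does not contain~$\ZZ^2$. If $G$ is not hyperbolic then $|Y|$ contains a $2$-flat by the flat plane theorem, and Theorem~\ref{thm:main} applies.

(2) By (C1) every infinite $W_K$ has an element of infinite order, and if $K$ is affine then $W_K$ contains $\ZZ^{|K|-1}$. So $W$ contains $\ZZ^{\rk(W)}$, and $\Sigma$ contains a flat of dimension $\rk(W)$. By Theorem~\ref{thm:main}, $G$ contains $\ZZ^{\rk(W)}$. Conversely, if $G$ contains $\ZZ^n$ then $|\Delta|$ contains an $n$-flat, and $n\leq\rk(W)$ by (D4) and Lemma~\ref{lem:growth}.
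\end{proof}

\subsection{Proof of Theorem~\ref{thm:density}}

The next lemma is a form of Poincar\'e recurrence. Recurrence is also used to produce elements of lattices in \cite{BB,KOP}.

\begin{lemma}\label{lem:recurrence}
Let $G$ act geometrically on $\Delta$, let $u$ be straight, and let $\delta(C,D)=u$. There are $\theta\in G$ and $m\geq 1$ with $\delta(C,\theta C)=u^m$ and $\delta(D,\theta C)=u^{m-1}$.
\end{lemma}

\begin{proof}
For $s\in S$ define a matrix $P_s$ indexed by~$\Delta$ as follows. If $\delta(E,E')=s$, and the panel containing $E$ and $E'$ has $q+1$ chambers, put $P_s(E,E')=1/q$. All other entries are zero. Then $P_s$ is symmetric with row sums~$1$. Let $P=P_{s_1}\cdots P_{s_l}$, where $u=s_1\cdots s_l$ is reduced. The matrix $P$ is $G$-invariant, its row and column sums are $1$, and $P(E,E')>0$ if and only if $\delta(E,E')=u$.

For $G$-orbits $\cO,\cO'$ of chambers put
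$$
f(\cO,\cO')=\sum_{(E,E')}\frac{P(E,E')}{|G_E\cap G_{E'}|},
$$
where the sum is over representatives of the $G$-orbits on $\cO\times\cO'$. For $E\in\cO$, both $\sum_{\cO'}f(\cO,\cO')$ and $\sum_{\cO'}f(\cO',\cO)$ equal $1/|G_E|$. Thus $f$ is a flow on the finite set $G\backslash\Delta$ that is conserved at every vertex.

Consider the set of orbits that can be reached from $GD$ along edges of positive flow. No flow leaves this set, and so none enters it. Since $f(GC,GD)>0$, the set contains~$GC$. Lifting a path from $GD$ to $GC$ gives chambers $D=D_1,\ldots,D_m=\theta C$ with $\theta\in G$ and $\delta(D_i,D_{i+1})=u$. The lemma follows from (B1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
By (D4) a periodic flat has the form $\psi(F)$, with $\psi:W\to\Delta$ an isometry. Let $g\in G$ stabilise it. By (D3) there is an isometry $W\to\psi(W)$ agreeing with $g\psi$ on $F$, and it has the form $x\mapsto\psi(yx)$ for some $y\in W$. Thus $g$ acts on the flat as $y$ does. Hence the flat is rational.

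Now let $\psi(F)$ be a rational $n$-flat with $n\geq 1$, and let $\cB\subseteq F$ be bounded. We may assume that $x_0=1$. Let $w$ and the adapted subgroup $A$ be as in Proposition~\ref{prop:rational}. Only finitely many chambers meet $\cB$, so $\cB\subseteq|\conv\{w^{-k},w^k\}|$ for some $k\geq 1$.

Apply Lemma~\ref{lem:recurrence} with $u=w^{2k}$, $C=\psi(w^{-k})$ and $D=\psi(w^k)$. Then $C\in\Delta_{u^m}(\theta)$, and Proposition~\ref{prop:chart} gives an isometry $\phi_C$ defined on $\Omega_{u^m}=\Omega_w$. By (B1) we have $\phi_C(u)=D$, and so $x\mapsto\phi_C(w^kx)$ agrees with $\psi$ on $\conv\{w^{-k},w^k\}$. Since $\phi_C$ extends to $W$ and $w^kF=F$, the set $\phi_C(F)$ is an $n$-flat containing~$\psi(\cB)$. Since $F\subseteq|\Omega_w|$, the group $\pi(A')$ of Theorem~\ref{thm:closing} acts on this flat as $A'$ acts on $F$. Hence the flat is periodic.
\end{proof}

\section{Twin buildings and Kac--Moody groups}\label{sec:5}

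Let $(\Delta_+,\Delta_-)$ be a twin building of type $(W,S)$, with codistance $\delta^*:\Delta_+\times\Delta_-\to W$ (see \cite[\S5.8]{AB}). We use the following property. If $\delta^*(C,D)=c$ and $C'$ is $s$-adjacent to $C$, then $\delta^*(C',D)\in\{c,sc\}$, and the longer of these two values is taken at exactly one chamber of the panel. The same holds in the second variable, with $\{c,cs\}$. A pair $(C,D)$ is \textit{opposite} if $\delta^*(C,D)=1$.

The product $\Delta_+\times\Delta_-$ is a building with Weyl group $W\times W$. If $W$ is infinite, a group preserving $\delta^*$ has infinitely many orbits on it. To apply Theorem~\ref{thm:closing} we must therefore bound the codistance on the image of~$\phi_C$.

\subsection{Twin buildings of Euclidean type}

In this subsection every irreducible component of $S$ is affine. So $W$ acts cocompactly on a Euclidean space $E$ of dimension $r=\rk(W)$. Let $\Lambda\leq W$ be the translation lattice and let $\overline W$ be the finite group of linear parts. Write $\bar h$ for the linear part of $h\in W$. Let $a_1,\ldots,a_r$ be simple roots for $\overline W$, with dual basis $\omega_1,\ldots,\omega_r$. All translations are straight.

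Call $(\lambda_+,\lambda_-)\in\Lambda\times\Lambda$ \textit{unbalanced} if neither vector is parallel to a wall, and
$$
\<\lambda_+,\nu\>\neq\<\lambda_-,\nu'\>\quad\text{for all $1\leq i\leq r$ and all $\nu,\nu'\in\overline W\omega_i$}.
$$
This excludes finitely many linear hyperplanes. So unbalanced pairs exist, and their positive multiples are unbalanced. The condition plays the part of hyper-regularity in the work of Prasad and Raghunathan~\cite{PR}.

\begin{prop}\label{prop:bounded}
Let $\phi_\pm:W\to\Delta_\pm$ be isometries, and put $c(x,y)=\delta^*(\phi_+(x),\phi_-(y))$. If $c(\lambda_+x,\lambda_-y)=c(x,y)$ for all $x,y\in W$, where $(\lambda_+,\lambda_-)$ is unbalanced, then $c$ takes only finitely many values.
\end{prop}

\begin{proof}
Start with any pair of alcoves. Choose points $p_+$ and $p_-$ in their interiors so that the line
$$(p_+(t),p_-(t))=(p_++t\lambda_+,\ p_-+t\lambda_-)$$
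never lies on two walls of $E\times E$ at once. When it lies on no wall, let $x$ and $y$ be the alcoves containing $p_+(t)$ and $p_-(t)$, write $c=c(x,y)$, and put
$$
h=xcy^{-1}\in W\quad\text{and}\quad \xi(t)=hp_-(t)-p_+(t).
$$
The vector $\xi(t)$ joins a point of the alcove $x$ to a point of the alcove~$xc$. So it suffices to bound $|\xi(t)|$ independently of the line. Note that $\xi(t+1)=\xi(t)$.

If $c$ changes when the line crosses a wall, then $h$ does not. If $c$ does not change, we are in one of two cases.
\begin{compactenum}[$(a)$]
\item The alcove $x$ becomes $xs$, and $\ell(sc)>\ell(c)$. Let $M$ be the wall between $x$ and $xs$, let $\tau$ be its reflection, and let $e$ be its unit normal pointing towards~$xs$. Then $h$ becomes $\tau h$ and $\xi$ becomes $\bar\tau\xi$. The alcoves $x$ and $xc$ are on the same side of $M$, so the incoming values satisfy $\<e,\xi\><0$ and $\<e,\lambda_+\>>0$.
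\item The alcove $y$ becomes $ys$, and $\ell(cs)>\ell(c)$. Let $M$ be the wall between $xc$ and $xcs$, let $\tau$ be its reflection, and let $e$ be its unit normal pointing towards~$xcs$. Then $h$ becomes $\tau h$ and $\xi$ is unchanged. The alcoves $x$ and $xc$ are on the same side of $M$, so the incoming values satisfy $\<e,\xi\>>0$ and $\<e,\bar h\lambda_-\>>0$.
\end{compactenum}
It follows that the dominant vector $\xi^+(t)$ in the orbit $\overline W\xi(t)$ extends to a continuous function of $t$, of period~$1$ and with Lipschitz constant $L=|\lambda_+|+|\lambda_-|$. We claim that $\<a_i,\xi^+(t)\>\leq L|a_i|$ for all $i$ and $t$. This will prove the proposition.

Suppose that the claim fails for some~$i$. Then $\<a_i,\xi^+(t)\>>0$ for all $t\in\RR$. Consider the continuous periodic function
$$
f(t)=\<\xi^+(t),\omega_i\>=\max\{\<\xi(t),\nu\>\mid\nu\in\overline W\omega_i\}.
$$
The maximum is attained at a unique~$\nu$. Indeed, if $\nu'\in\overline W\omega_i$ and $\nu'\neq\omega_i$, then $\omega_i-\nu'$ is a nonnegative combination of simple roots in which $a_i$ has coefficient $\<\omega_i-\nu',\omega_i\>>0$. So $\nu$ is constant between consecutive crossings, and there $f$ is affine with slope
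$$
\<\bar h\lambda_-,\nu\>-\<\lambda_+,\nu\>.
$$
This slope is never zero, because $(\lambda_+,\lambda_-)$ is unbalanced.

The slope can change only at a crossing of type $(a)$ or~$(b)$. There the inequality $\<\xi,\nu\>\geq\<\xi,\bar\tau\nu\>$ gives $\<e,\xi\>\<e,\nu\>\geq 0$. In case $(a)$ we get $\<e,\nu\>\leq 0$. The vector $\nu$ becomes $\bar\tau\nu$, and the slope changes by $2\<e,\lambda_+\>\<e,\nu\>\leq 0$. In case $(b)$ we get $\<e,\nu\>\geq 0$. The vector $\nu$ is unchanged, and the slope changes by $-2\<e,\bar h\lambda_-\>\<e,\nu\>\leq 0$. Thus $f$ is concave. A concave periodic function is constant, and this contradicts the fact that the slope is never zero.
\end{proof}

\begin{thm}\label{thm:twin}
Let $(\Delta_+,\Delta_-)$ be a thick locally finite twin building of Euclidean type and dimension~$r$. Let $G$ act on both halves, preserving the distances and the codistance. If $G$ has finite stabilisers on $\Delta_+\times\Delta_-$ and finitely many orbits on opposite pairs, then $G$ contains~$\ZZ^{2r}$.
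\end{thm}

\begin{proof}
Let $\Delta=\Delta_+\times\Delta_-$. If $(C_+,C_-)$ is opposite, then each panel of $C_+$ contains exactly one chamber not opposite~$C_-$. By thickness it contains a chamber other than $C_+$ that is opposite $C_-$, and the same holds with the signs exchanged. Thus, starting from an opposite pair, we can follow a gallery of any type in $\Delta$ through opposite pairs.

Fix an unbalanced $u\in\Lambda\times\Lambda$. We obtain opposite pairs $C_0,C_1,\ldots\in\Delta$ with $\delta(C_k,C_{k+1})=u$ for all $k$. Two of them lie in the same orbit. Since $u$ is straight, this gives $\theta\in G$ and $C\in\Delta_w(\theta)$, where $w=(\lambda_+,\lambda_-)$ is a positive multiple of~$u$.

No wall is parallel to $w$, so $\Omega_w=W\times W$ by Lemma~\ref{lem:hull}, and $\Lambda\times\Lambda$ is adapted to~$w$. The isometry $\phi_C$ is a product of isometries $\phi_\pm:W\to\Delta_\pm$. Since $\theta$ preserves $\delta^*$, Proposition~\ref{prop:chart} shows that they satisfy the hypothesis of Proposition~\ref{prop:bounded}. So the codistance is bounded on the image of~$\phi_C$.

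A pair at codistance $c$ is joined to an opposite pair by a gallery of length~$\ell(c)$. By local finiteness, the image of $\phi_C$ therefore meets only finitely many $G$-orbits. Now apply Theorem~\ref{thm:closing}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:KM}}

Let $G$ be a split minimal Kac--Moody group over $\FF_q$ in the sense of Tits \cite{Tits}; see also \cite{Mar2}. In this subsection $\Phi$ denotes its set of real roots, in the root lattice~$Q$. The group $G$ is generated by a finite torus $T$ and root groups $U_\alpha$ of order $q$, for $\alpha\in\Phi$, and these form an RGD system of type $(W,S)$. We use the following standard facts.
\begin{compactenum}[(K1)]
\item A group with an RGD system $((U_\alpha),T)$ acts on a thick twin building, transitively on opposite pairs and with stabiliser~$T$. The $s$-panels have $|U_{\alpha_s}|+1$ chambers \cite[Chapter~8]{AB}.
\item If $\beta\neq\gamma$ form a prenilpotent pair, then only finitely many real roots have the form $i\beta+j\gamma$ with integers $i,j\geq 1$, and $[U_\beta,U_\gamma]$ lies in the group generated by their root groups \cite{Tits}.
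\item For real roots $\beta$ and $\gamma$, the integers $\<\beta,\gamma^\vee\>$ and $\<\gamma,\beta^\vee\>$ have the same sign \cite[Chapter~5]{MP}.
\end{compactenum}

We reduce to the Euclidean case by replacing each non-affine component with a suitable infinite dihedral group.

\begin{lemma}\label{lem:dihedral}
If $W_K$ is infinite, then there are real roots $\beta_k$ of $W_K$, for $k\in\ZZ$, such that
\begin{compactenum}[$(1)$]
\item the half-apartments of the $\beta_k$ form a strictly monotone chain, and $r_{\beta_k}\beta_j=-\beta_{2k-j}$;
\item $[U_{\beta_j},U_{\beta_k}]=[U_{-\beta_j},U_{-\beta_k}]=1$ for all $j\neq k$.
\end{compactenum}
\end{lemma}

\begin{proof}
The group $W_K$ has infinitely many reflections. By (C1), two of them, say $r_\alpha$ and $r'$, have a product of infinite order. Let $g$ be a positive power of $r'r_\alpha$ that acts trivially on $Q/2Q$, and put $\beta_k=g^k\alpha$. Then $g$ is a nontrivial translation of the infinite dihedral group $\<r_\alpha,r'\>$, and $r_\alpha gr_\alpha=g^{-1}$. This gives~(1).

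Let $\beta\neq\gamma$ be two of the~$\beta_k$. Their half-apartments are nested, so they form a prenilpotent pair. Since $r_\beta r_\gamma$ has infinite order, $\<\beta,\gamma^\vee\>\<\gamma,\beta^\vee\>\geq 4$. If both factors were negative then $\NN\beta+\NN\gamma$ would contain infinitely many real roots, contrary to (K2). So both are positive.

Suppose that $\eta=i\beta+j\gamma$ is a real root, with $i,j\geq 1$. Then $\<\eta,\beta^\vee\>$ and $\<\eta,\gamma^\vee\>$ are positive. By (K3), so are $\<\beta,\eta^\vee\>$ and $\<\gamma,\eta^\vee\>$. The equation $2=i\<\beta,\eta^\vee\>+j\<\gamma,\eta^\vee\>$ now forces $i=j=1$. But then $\eta=\beta+\gamma\in 2Q$, whereas a real root is a primitive vector of~$Q$. So there is no such $\eta$, and (2) follows from (K2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KM}]
Let $r=\rk(W)$. By (K1) and local finiteness, $G$ acts with finite stabilisers on $\Delta_+\times\Delta_-$. If $G$ contains $\ZZ^n$, then the flat torus theorem gives an $n$-flat in the realisation of this building. By (D4) and Lemma~\ref{lem:growth} we have $n\leq\rk(W\times W)=2r$.

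For the converse we may assume that $r\geq 1$. Choose $J\subseteq S$ attaining $\rk(W)$ and having no spherical component. For an affine component $K$ of $J$, let $\Phi'_K$ be the set of all real roots of~$W_K$. For any other component let $\Phi'_K=\{\pm\beta_k\mid k\in\ZZ\}$, with $\beta_k$ as in Lemma~\ref{lem:dihedral}. By part (1) of that lemma, the latter set is the system of half-apartments of an infinite dihedral group. Thus $\Phi'=\bigcup_K\Phi'_K$ is the system of half-apartments of a reflection subgroup $W'\leq W$ of Euclidean type and dimension~$r$. We take as fundamental chamber of $W'$ the one containing the fundamental chamber of $W$, so that the positive roots of $\Phi'$ are positive in~$\Phi$.

Let $H$ be generated by $T$ and the groups $U_\alpha$ with $\alpha\in\Phi'$. We claim that these subgroups form an RGD system of type~$W'$. Consider first the commutator axiom. Within an affine component it is inherited from~$G$. Within any other component the prenilpotent pairs are $\pm\{\beta_j,\beta_k\}$, and Lemma~\ref{lem:dihedral}(2) applies. Root groups from different components commute by (K2), because the support of a root is connected.

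The other axioms are inherited from~$G$. Indeed, the $U_\alpha$ are nontrivial and normalised by~$T$. For every real root $\alpha$ and every nontrivial $u\in U_\alpha$, the set $U_{-\alpha}uU_{-\alpha}$ contains a lift of $r_\alpha$, which permutes the root groups as $r_\alpha$ permutes the roots, and two such lifts differ by an element of~$T$. Finally, a negative root group of $G$ meets the group generated by the positive root groups trivially. This proves the claim.

By (K1), $H$ acts on a thick locally finite twin building of type $W'$, transitively on opposite pairs and with finite stabilisers. Theorem~\ref{thm:twin} shows that $H$, and hence $G$, contains~$\ZZ^{2r}$.
\end{proof}

\begin{remark}
The hypothesis in Proposition~\ref{prop:bounded} that the pair is unbalanced cannot be dropped. On a twin apartment we have $c(x,y)=x^{-1}y$, which is unbounded and is invariant under every pair $(\lambda,\lambda)$. Our results also leave open whether an arbitrary non-uniform lattice in a locally finite building contains $\ZZ^{\rk(W)}$, since in that generality there is no codistance with which to verify the hypothesis of Theorem~\ref{thm:closing}.
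\end{remark}

\end{document}
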